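\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\n}{\mathfrak n}

\title{Residual finiteness of Artin groups of hyperbolic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an Artin group is residually finite whenever its Coxeter group is word hyperbolic. This covers the groups $A_{2,3,2n+1}$, and it follows that every triangle Artin group is residually finite. The proof uses a faithful action on a polynomial ring to produce finite quotients of the pure Artin group, and then passes from these to finite quotients of the Artin group.
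\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a finite set, and give each pair of distinct elements $s,t\in S$ a label $m_{st}\in\{2,3,\dots,\infty\}$. The associated \emph{Artin group} is
\[
A=\langle S\mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ whenever } m_{st}<\infty\rangle .
\]
Imposing $s^2=1$ gives the Coxeter group $W$, and the kernel of $A\to W$ is the \emph{pure Artin group} $PA$. We say that $A$ is of \emph{hyperbolic type} if $W$ is word hyperbolic. When $|S|=3$ and the labels are $M\le N\le P$, we call $A$ a \emph{triangle Artin group} and denote it by $A_{M,N,P}$. A group is \emph{residually finite} if its finite index subgroups have trivial intersection.

Residual finiteness of $A_{M,N,P}$ follows from linearity when $W$ is finite \cite{CW,Di}, and from work of Squier \cite{Sq} when $W$ is Euclidean. Jankiewicz \cite{J1,J2,J3} proved it when $M>2$ or $N>3$, and Meyer \cite{Me} proved it for $A_{2,3,2n}$ with $n>3$. These arguments start from a splitting as a graph of free groups. Wu and Ye \cite{WY} showed that $A_{2,3,2n+1}$ has no such splitting for $n\ge3$, and these groups have remained open.

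In higher rank, residual finiteness is known for spherical type, for even FC type \cite{BMP}, and for several further families \cite{BJP,Go,J1,JS}. Mangioni and Sisto \cite{MS} showed that it would hold for all Artin groups of large and hyperbolic type if all hyperbolic groups were residually finite, but a counterexample to that hypothesis has since been announced \cite{O3}. We prove the following.

\begin{theorem}\label{main}
Every Artin group of hyperbolic type is residually finite.
\end{theorem}

\begin{corollary}\label{triangle}
Every triangle Artin group is residually finite.
\end{corollary}

Theorem \ref{main} places no bound on the rank or the dimension. By Moussong's criterion \cite[Chapter 12]{Da}, it applies unless $S$ contains an irreducible affine subset of size at least $3$, or two commuting subsets that generate infinite subgroups of $W$. For example, it applies whenever all labels are at least $4$. We do not settle whether all Artin groups are residually finite. Hyperbolicity is used in Lemma \ref{cone} and throughout Section \ref{sec:close}.

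\subsection{Proof strategy}

We do not use a splitting of $A$. In Section \ref{sec:action} we let $A$ act on sequences in the unipotent group of a Kac--Moody algebra. The formula is a commutative analogue of the braid symmetries of Kashiwara, Kim, Oh and Park \cite{KKOP1}, and is modeled on the braid group actions on Stokes data in \cite{DKP,Bo}. The symmetries of \cite{KKOP1} were shown to be faithful in finite type in \cite{KKOP2}.

In Section \ref{sec:faithful} we prove that our action is faithful, by lowering paths in the Cayley graph with respect to a well-ordered height read from the top layer of a polynomial. This strategy is that of the ``harmonic heights'' used in \cite{O1,O2} for a categorical action. Our height is defined differently, and no result of those papers is used.

In Section \ref{sec:pure} we deduce that each nontrivial element of $PA$ survives in a finite quotient that sees only finitely many walls of the Davis complex. In Section \ref{sec:close} we make such a quotient periodic, by cutting and pasting covering spaces in the spirit of the combination theorems of Gitik \cite{Gi} and Baker--Cooper \cite{BC}. This step relies on the following theorem. Virtual specialness of $W$ is proved in \cite{HW2}, and the consequence for subgroups is in \cite[Section 7]{HW1}; see also \cite[Theorem 1.3]{CDW}.

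\begin{theorem}[Haglund--Wise]\label{HW}
A word hyperbolic Coxeter group has a torsion-free finite index subgroup $W_0$ in which every quasiconvex subgroup is separable and is a retract of a finite index subgroup.
\end{theorem}

Section \ref{sec:end} assembles the proofs of Theorem \ref{main} and Corollary \ref{triangle}.

\section{An action of $A$ on sequences}\label{sec:action}

\subsection{Conventions}
From now on $W$ is word hyperbolic. Adjoining a generator whose labels are all infinite replaces $A$ by $A*\Z$ and $W$ by $W*\Z/2$. We may therefore assume that every $s\in S$ has at least one infinite label.

Let $V$ be the real vector space with basis $(\alpha_s)_{s\in S}$, and let $V_+$ be the cone of vectors with nonnegative coordinates. Define a symmetric form by $(\alpha_s,\alpha_s)=2$, by $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$ for finite labels, and by $(\alpha_s,\alpha_t)=-3$ for infinite labels. The group $W$ acts by $s\gamma=\gamma-(\gamma,\alpha_s)\alpha_s$, and the usual theory of roots and chambers applies \cite[Section 1]{Kr}. We write $C\subset V^*$ for the closed fundamental chamber. The Tits cone $WC$ is convex.

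We write $\bar x\in W$ for the image of $x\in A$, and $\tilde w\in A$ for the positive lift of a reduced word for $w\in W$. We write $x\le y$ if $x^{-1}y$ is a positive word. A \emph{path} is a path in the Cayley graph of $A$, whose edges are the pairs $\{x,xs\}$. A subset $T\subseteq S$ is \emph{spherical} if $W_T$ is finite. In that case $w_T$ is the longest element of $W_T$, and each coset $xA_T$ is a lattice for the order defined by positive words in $T$ \cite{BS,vdL}.

\subsection{Unfolding}
To handle arbitrary labels we unfold the diagram, as in \cite{Cr,HL}. Let $J$ be the product of the sets $\{1,\dots,m_{st}-1\}$ over all unordered pairs with finite label. For $j\in J$ put $d_j=\prod\sin(\pi j_{st}/m_{st})>0$. Let $I=S\times J$ and $I_s=\{s\}\times J$.

Define a symmetric generalized Cartan matrix on $I$ as follows. For $s\ne t$, its entry at $(s,j),(t,j')$ is
\begin{itemize}
\item $-1$ if $m_{st}<\infty$ and $j,j'$ differ only in the coordinate $\{s,t\}$, where they differ by $1$,
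\item $-3$ if $m_{st}=\infty$ and $j=j'$.
\end{itemize}
All other off-diagonal entries are $0$. Let $\mathfrak g$ be the corresponding Kac--Moody algebra over $\Q$ \cite{Kac}. It has generators $e_i,f_i$, positive part $\n$, Chevalley involution $\omega$, and root lattice $\Lambda$ with simple roots $\epsilon_i$. The automorphisms
\[
\sigma_i=\exp(\operatorname{ad}e_i)\exp(-\operatorname{ad}f_i)\exp(\operatorname{ad}e_i)
\]
lift the simple reflections, satisfy the braid relations and commute with $\omega$. Moreover $\sigma_i^2$ acts on the root space $\mathfrak g_\nu$ by $(-1)^{(\nu,\epsilon_i)}$.

Let $\sigma_s$ be the product of the commuting automorphisms $\sigma_i$, $i\in I_s$. If $m_{st}=m<\infty$, the diagram on $I_s\cup I_t$ is a disjoint union of diagrams of type $A_{m-1}$, each colored alternately by $s$ and $t$. These have Coxeter number $m$, so both alternating products of $m$ factors $\sigma_s,\sigma_t$ are reduced lifts of the longest element, and they are equal. Thus $W$ acts on $\Lambda$, and $\sigma_w=\sigma_{s_1}\cdots\sigma_{s_r}$ does not depend on the reduced word $s_1\cdots s_r$ for $w$.

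Define $\deg:\Lambda\to V$ by $\deg\epsilon_{(s,j)}=d_j\alpha_s$. The identity $\sin(a-b)+\sin(a+b)=2\sin a\cos b$ gives
\begin{equation}\label{eq:deg}
(\deg\nu,\alpha_s)=\sum_{j\in J}d_j\,(\nu,\epsilon_{(s,j)}),
\end{equation}
so $\deg$ is $W$-equivariant. Below, ``graded'' means graded by $\Lambda$, and the \emph{degree} of a homogeneous element is the corresponding vector in $V$.

\subsection{The action}
Let $U$ be the pro-unipotent group of $\n$, that is, the product of the positive root spaces with the Baker--Campbell--Hausdorff multiplication. Its coordinate ring $\cO$ is a graded polynomial ring, in which a coordinate on $\mathfrak g_\nu$ has grade $\nu$.

For $w\in W$, let $U_w$ be the subgroup formed by the root spaces with $w^{-1}\deg\nu\in -V_+$, and let $U^w$ be the subgroup formed by the remaining ones. By induction on the height of roots, multiplication gives graded polynomial isomorphisms $U_w\times U^w\to U$ and $U^w\times U_w\to U$. The subgroup $U_s$ is abelian, with Lie algebra spanned by the $e_i$, $i\in I_s$, and $U^s$ is normal.

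Consider sequences $u=(u_k)_{k\in\Z}$ in $U$. We call $u_k$ the $k$th \emph{layer}. Let $\cR=\bigotimes_{k\in\Z}\cO$ be the ring of polynomial functions of $u$. Given $w\in W$, write $u_k=a_kb_k$ with $a_k\in U_w$ and $b_k\in U^w$, and put
\begin{equation}\label{eq:action}
(u\cdot\tilde w)_k=\sigma_w^{-1}(b_k)\;\omega\sigma_w^{-1}(a_{k+1}).
\end{equation}

\begin{lemma}
Formula \eqref{eq:action} defines a right action of $A$ by polynomial automorphisms.
\end{lemma}
\begin{proof}
The maps $\sigma_w^{-1}:U^w\to U^{w^{-1}}$ and $\omega\sigma_w^{-1}:U_w\to U_{w^{-1}}$ are isomorphisms, so \eqref{eq:action} is an automorphism. The braid relations follow once we show that $(u\cdot\tilde w)\cdot s=u\cdot\widetilde{ws}$ whenever $\ell(ws)>\ell(w)$.

Write $b_k=\sigma_w(a'_k)b'_k$ with $a_k'\in U_s$ and $b_k'\in U^{ws}$. Then $a_k\sigma_w(a_k')$ is the $U_{ws}$-factor of $u_k$. Also
\[
(u\cdot\tilde w)_k=a_k'\cdot\big(\sigma_w^{-1}(b_k')\,\omega\sigma_w^{-1}(a_{k+1})\big),
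\]
and the bracket lies in $U^s$ because $w\alpha_s\in V_+$. Hence
\begin{align*}
((u\cdot\tilde w)\cdot s)_k&=\sigma_{ws}^{-1}(b_k')\,\omega\sigma_{ws}^{-1}(a_{k+1})\,\omega\sigma_s^{-1}(a'_{k+1})\\
&=\sigma_{ws}^{-1}(b_k')\,\omega\sigma_{ws}^{-1}\big(a_{k+1}\sigma_w(a'_{k+1})\big)=(u\cdot\widetilde{ws})_k.\qedhere
\end{align*}
\end{proof}

We let $A$ act on $\cR$ on the left by $(xF)(u)=F(u\cdot x)$.

\section{Faithfulness of the action}\label{sec:faithful}

Fix $j\in J$, and let $F\in\cR$ be the product over $s\in S$ of the $e_{(s,j)}$-coordinates of the layer $u_0$. The goal of this section is the following theorem.

\begin{theorem}\label{faithful}
If $g\in A$ is nontrivial, then $gF$ is not a scalar multiple of $F$.
\end{theorem}

For $x\in A$ put $F_x=x^{-1}F$, so that $F_{xs}(u\cdot s)=F_x(u)$. Let $\cD_K$ be the set of $x\in A$ such that $F_x$ depends only on the layers $u_k$ with $k\le K$. We fix $K$ until Section \ref{sec:pf}.

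\subsection{The polytope of the top layer}

Formula \eqref{eq:action} shows the following for $x\in\cD_K$.
\begin{itemize}
\item If $y\ge x$, then $y\in\cD_K$.
\item We have $x\tilde w^{-1}\in\cD_K$ if and only if $F_x$ is invariant under right multiplication of $u_K$ by $U_{w^{-1}}$.
\end{itemize}

\begin{lemma}\label{meet}
If $y,y'\in\cD_K$ lie in one coset of $A_T$ with $T$ spherical, then there is $z\in\cD_K$ with $z\le y$ and $z\le y'$.
\end{lemma}
\begin{proof}
Let $\mathcal I$ be the finite set of elements of $\cD_K$ that lie between the meet and the join of $y,y'$ in the coset. Draw an arrow $x\to xs^{-1}$, for $s\in T$, when both ends lie in $\mathcal I$.

Suppose there are arrows from $x$ to $xs^{-1}$ and to $xt^{-1}$. Then $F_x$ is right invariant under $U_s$ and $U_t$, which generate $U_{w_{\{s,t\}}}$. So the meet $x\tilde w_{\{s,t\}}^{-1}$ of $xs^{-1}$ and $xt^{-1}$ lies in $\mathcal I$. Since $\cD_K$ is closed upward, the arrows are locally confluent, and $y$ and $y'$ can both be reached from their join. By Newman's diamond lemma they have a common descendant.
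\end{proof}

\begin{definition}
For $x\in\cD_K$, write $F_x=\sum G_l\,g_l(u_K)$, where the $G_l$ are linearly independent functions of the lower layers. Let $\cN_x\subset\cO$ be the smallest graded subspace that contains $1$ and the $g_l$ and is stable under left translations. It is finite dimensional. Let $\Pi_x\subset V_+$ be the convex hull of its degrees, and put $\phi_x(\xi)=\max_{\gamma\in\Pi_x}\langle\xi,\gamma\rangle\ge0$ for $\xi\in V^*$.
\end{definition}

Note that $x\in\cD_{K-1}$ if and only if $\Pi_x=\{0\}$.

\begin{lemma}\label{polytope}
For $x\in\cD_K$ and $s\in S$,
\[
\Pi_{xs}-\R_{\ge0}\alpha_s=s\Pi_x-\R_{\ge0}\alpha_s
\qquad\text{and}\qquad
s\Pi_{xs}\subseteq\Pi_{xs}+\R_{\ge0}\alpha_s .
\]
\end{lemma}
\begin{proof}
Let $\cM$ be the restriction of $\cN_x$ to $U^s$. For $f\in\cN_x$ and $a\in U_s$, the function $b\mapsto f(ab)$ on $U^s$ lies in $\cM$. So every degree of $\cN_x$ is a degree of $\cM$ plus a nonnegative multiple of $\alpha_s$. Conversely, every degree of $\cM$ is a degree of $\cN_x$.

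Transport $\cM$ by $\sigma_s^{-1}$, and extend it to a space $\cM'$ of right $U_s$-invariant functions on $U$. The degrees of $\cM'$ are the images under $s$ of those of $\cM$. When we pass from $u$ to $u\cdot s$, the factor $a_K$ of $u_K=a_Kb_K$ becomes an independent variable of layer $K-1$. So the new coefficients $g_l$ are obtained by transporting the functions $b\mapsto g_l(ab)$, $a\in U_s$. As $U^s$ is normal, it follows that $\cN_{xs}$ is the span of the left $U_s$-translates of $\cM'$. These translations lower degrees by nonnegative multiples of $\alpha_s$. This proves the equality.

Right $U_s$-invariant functions on $U$ are functions on $U^s$, and on them left translation by $U_s$ is conjugation. The Lie algebra of $U^s$ is an integrable module for the commuting copies of $\mathfrak{sl}_2$ indexed by $I_s$. Hence so is its ring of functions, and $\cN_{xs}$ is a subspace stable under each $e_i$, $i\in I_s$.

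Let $f\in\cN_{xs}$ be nonzero of grade $\nu$, and put $n_i=(\nu,\epsilon_i)$. Apply $e_i^{n_i}$ for each $i\in I_s$ with $n_i>0$. By $\mathfrak{sl}_2$-theory the result is a nonzero element of $\cN_{xs}$. By \eqref{eq:deg}, its degree is $s\deg\nu$ minus a nonnegative multiple of $\alpha_s$. This proves the inclusion.
\end{proof}

In terms of $\phi$, the lemma gives
\begin{equation}\label{eq:fold}
\phi_x(s\xi)=\phi_{xs}(\xi)\le\phi_{xs}(s\xi)\qquad\text{whenever }\langle\xi,\alpha_s\rangle\ge0 .
\end{equation}
By induction on $\ell(w)$ we obtain
\begin{equation}\label{eq:apt}
\phi_{x\tilde w}(c)=\phi_x(wc)\qquad\text{for }w\in W,\ c\in C.
\end{equation}

\subsection{Heights}

Let $Z$ be the set of $\kappa\in V_+$ with $(\kappa,\alpha_s)\le0$ for all $s$. For $\kappa\in Z$ put $T(\kappa)=\{s:(\kappa,\alpha_s)=0\}$. It is standard that $w\kappa-\kappa\in V_+$ for all $w\in W$, and that the stabilizer of $\kappa$ is $W_{T(\kappa)}$.

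Put $\theta(\sum\gamma_s\alpha_s)=\sum\sqrt{\gamma_s}$ on $V_+$, and $\theta=-\infty$ elsewhere. Define
\[
\psi(\gamma)=\inf_{w\in W}\theta(w\gamma).
\]
This function is concave, upper semicontinuous and $W$-invariant, and it equals $\theta$ on $Z$.

\begin{lemma}\label{cone}\leavevmode
\begin{enumerate}
\item Every nonspherical subset of $S$ contains the support of a nonzero element of $Z$.
\item If $\kappa\in Z$ is nonzero, then $T(\kappa)$ is spherical.
\item If $\psi(\gamma)>0$, then $\gamma\in WZ$.
\item If $\psi$ has a positive maximum on a convex set, then the maximizer is unique.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T$ be irreducible and nonspherical. By the Perron--Frobenius theorem, the least eigenvalue of the Gram matrix of $T$ has an eigenvector $\eta$ with positive coordinates. This eigenvalue is at most $0$, so $\eta\in Z$, proving (1). In fact it is negative. Otherwise the Gram matrix is positive semidefinite and singular, so it has no entry $-3$. Then $W_T$ is affine of rank at least $3$, and it contains $\Z^2$.

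Suppose that $T\subseteq T(\kappa)$. Then $(\eta,\kappa)=0$, so $(\eta,\alpha_t)=0$ for every $t$ in the support of $\kappa$. Thus this support is disjoint from $T$ and commutes with it. It is nonspherical because $(\kappa,\kappa)\le0$. Again $W$ contains $\Z^2$, and this contradiction proves (2).

For (3), start from $\gamma_0=\gamma$. While $\gamma_n\notin Z$, put $\gamma_{n+1}=s_n\gamma_n$, where $s_n$ maximizes $(\gamma_n,\alpha_{s})$. Suppose this never stops. The $\gamma_n$ decrease strictly within $V_+$, so they converge to some $\kappa\in Z$ with $\theta(\kappa)\ge\psi(\gamma)>0$. Eventually $s_n\in T(\kappa)$. By (2) the sequence then takes only finitely many values, a contradiction.

For (4), suppose $\gamma\neq\gamma'$ are maximizers with midpoint $\eta$. By (3), $\psi(\eta)=\theta(w\eta)$ for some $w$. Strict concavity of $\theta$ gives $\psi(\eta)>\frac12(\psi(\gamma)+\psi(\gamma'))$, which is absurd.
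\end{proof}

\begin{definition}
The \emph{height} of $x\in\cD_K$ is $\mu(x)=\max_{\Pi_x}\psi\ge0$. If $\mu(x)>0$, we write $\gamma_x$ for the maximizer.
\end{definition}

\begin{lemma}\label{edge}
For $x\in\cD_K$ and $s\in S$ we have $\mu(x)\le\mu(xs)$. If $\mu(xs)>0$, then one of the following holds:
\begin{enumerate}
\item $\mu(x)=\mu(xs)$, $\ \gamma_{xs}=s\gamma_x$, and $(\gamma_x,\alpha_s)\ge0$;
\item $\mu(x)<\mu(xs)$, $\ (\gamma_{xs},\alpha_s)=0$, and either $\mu(x)=0$ or $(\gamma_x,\alpha_s)\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a line parallel to $\alpha_s$, use $(\gamma,\alpha_s)$ as coordinate. Then $\psi$ is even and concave on the line. By Lemma \ref{polytope}, $\Pi_x$ and $\Pi_{xs}$ meet the same lines, and if $\Pi_x$ meets one in $[a,b]$ then $\Pi_{xs}$ meets it in $[a',-a]$ with $a'\le a$. So on this line $\psi$ is maximized over $\Pi_{xs}$ at $-\max(a,0)$, and over $\Pi^+=\Pi_x+\R_{\ge0}\alpha_s$ at $\max(a,0)$. Hence $\mu(xs)=\max_{\Pi^+}\psi\ge\mu(x)$.

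If $\mu(xs)>0$, then $(\gamma_{xs},\alpha_s)\le0$, and $s\gamma_{xs}$ is the unique maximizer on $\Pi^+$. If the heights are equal, this gives (1).

Suppose the heights differ. Then $s\gamma_{xs}\notin\Pi_x$, so its coordinate $\max(a,0)$ is $0$. Write $s\gamma_{xs}=\eta+t\alpha_s$ with $\eta\in\Pi_x$ and $t\ge0$. If $\mu(x)>0$ and $(\gamma_x,\alpha_s)>0$, then for small $\varepsilon>0$ the point $\eta'=(1-\varepsilon)\gamma_x+\varepsilon\eta$ of $\Pi_x$ has positive coordinate. So $\psi(\eta')\ge\psi(\eta'+\varepsilon t\alpha_s)>\mu(x)$ by concavity, a contradiction.
\end{proof}

\begin{lemma}\label{wellorder}
The set of heights is well ordered. If $\mu(x)=0$, then there is $y\in\cD_{K-1}$ with $y\ge x$.
\end{lemma}
\begin{proof}
For $\xi\in WC$ put $\Theta(\xi)=\sup_\gamma(\psi(\gamma)-\langle\xi,\gamma\rangle)\in[0,\infty]$. This function is convex and $W$-invariant. For $c$ in the interior of $C$, put $\theta^*(c)=\sum_s1/(4\langle c,\alpha_s\rangle)$. Then $\theta(\gamma)=\inf_c(\langle c,\gamma\rangle+\theta^*(c))$, so $\Theta(c)\le\theta^*(c)$. It follows that
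\[
\psi(\gamma)=\inf_{\xi\in WC}\big(\langle\xi,\gamma\rangle+\Theta(\xi)\big).
\]
Apply the minimax theorem \cite{Fan} to the compact convex set $\Pi_x$ and the convex set $\{\Theta<\infty\}$. Together with \eqref{eq:apt}, it gives
\[
\mu(x)=\inf_{w\in W}h(x\tilde w),\qquad\text{where }\ h(y)=\inf_{c\in C}\big(\phi_y(c)+\Theta(c)\big).
\]

The grades of $\cN_y$ form a finite subset of $\mathbb N^I$. If each of them is coordinatewise at most some grade of $\cN_{y'}$, then $h(y)\le h(y')$. By Higman's lemma \cite{Hi}, every infinite sequence of finite subsets of $\mathbb N^I$ has a term dominated in this way by a later term. So the values of $h$ are well ordered. The infimum over $w$ is therefore attained, and the heights are well ordered.

If $\mu(x)=0$, choose $y=x\tilde w$ with $h(y)=0$. Let $T$ be the largest support of a point of $\Pi_y$. If $T$ is nonspherical, then by Lemma \ref{cone}(1) some nonzero $\kappa\in Z$ is coordinatewise at most a point of $\Pi_y$. Then $\phi_y(c)+\Theta(c)\ge\psi(\kappa)>0$ for all $c\in C$, a contradiction. So $T$ is spherical and $w_T\Pi_y\subset-V_+$. By \eqref{eq:apt}, $y\tilde w_T\in\cD_{K-1}$.
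\end{proof}

\subsection{Lowering paths}

\begin{lemma}\label{lower}
If two elements of height at most $\lambda_0$ are joined by a path in $\cD_K$, then they are joined by a path in $\cD_K$ on which $\mu\le\lambda_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{wellorder} we may choose a path whose greatest height $\lambda$ is least possible. Suppose $\lambda>\lambda_0$. Call an element of $\cD_K$ \emph{low} if its height is less than $\lambda$. Let $x_0,\dots,x_n$ be a maximal subpath of height $\lambda$, and let $y,y'$ be the vertices just before and after it. It suffices to join $y$ to $y'$ by a low path.

By Lemma \ref{edge} the vectors $\gamma_{x_i}$ lie in one $W$-orbit. This orbit meets $Z$ in a single point $\kappa$, and $T=T(\kappa)$ is spherical. For $\gamma\in W\kappa$, let $w_\gamma$ be the shortest element with $w_\gamma\kappa=\gamma$. We use two standard properties of shortest coset representatives.
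\begin{itemize}
\item[(a)] We have $(\gamma,\alpha_s)>0$ if and only if $\ell(sw_\gamma)<\ell(w_\gamma)$. In that case $\tilde w_\gamma=s\,\tilde w_{s\gamma}$.
\item[(b)] If $(\gamma,\alpha_s)=0$, then $s\,\tilde w_\gamma=\tilde w_\gamma\, t$ for some $t\in T$.
\end{itemize}
For $x$ on the subpath put $\hat x=x\tilde w_{\gamma_x}$. If $\{x,xs\}$ is an edge of the subpath, then Lemma \ref{edge}(1) with (a) and (b) shows that $\widehat{xs}$ is $\hat x$ or $\hat xt$ with $t\in T$. So all the $\hat x_i$ lie in one coset of $A_T$.

By Lemma \ref{edge}, $x_0=ys$ for some $s$ with $(\gamma_{x_0},\alpha_s)=0$. Let $s_1\cdots s_r$ be a reduced word for $w_{\gamma_{x_0}}$, and put $\hat y=ys_1\cdots s_r$. By (b), $\hat yt=\hat x_0$ for some $t\in T$. We claim that $\hat y$ is low.

Put $\eta_l=s_l\cdots s_1\gamma_{x_0}$. By (a), $(\eta_{l-1},\alpha_{s_l})>0$ and $(\eta_l,\alpha_{s_l})<0$. Applying Lemma \ref{edge} $r$ times gives $\mu(\hat x_0)=\lambda$ and $\gamma_{\hat x_0}=\kappa$. If $\hat y$ is not low, then $\mu(\hat y)=\lambda$ and $\gamma_{\hat y}=t\kappa=\eta_r$. By Lemma \ref{edge} and descending induction on $l$, the element $ys_1\cdots s_l$ then has height $\lambda$ and maximizer $\eta_l$. For $l=0$ this is a contradiction, which proves the claim.

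In the same way we find a low element $\hat y'\ge y'$ in the same coset of $A_T$. Lemma \ref{meet} gives $z\in\cD_K$ with $z\le\hat y,\hat y'$. Since $\mu$ is monotone, positive paths from $y$ and $z$ to $\hat y$, and from $y'$ and $z$ to $\hat y'$, are low. Together they join $y$ to $y'$.
\end{proof}

\begin{lemma}\label{descend}
If two elements of $\cD_{K-1}$ are joined by a path in $\cD_K$, then they are joined by a path in $\cD_{K-1}$.
\end{lemma}
\begin{proof}
For $x\in\cD_K$ let $E(x)=\{y\in\cD_{K-1}:y\ge x\}$. By Lemmas \ref{lower} and \ref{wellorder}, we may assume that $E(x)\neq\emptyset$ at every vertex $x$ of the path. Since $E(xs)\subseteq E(x)$, it is enough to show that each $E(x)$ lies in one component of $\cD_{K-1}$.

First consider elements of the form $x\tilde w$. By \eqref{eq:apt}, $x\tilde w\in\cD_{K-1}$ if and only if $\phi_x$ vanishes at one, and hence at every, interior point of $wC$. The zero set of $\phi_x$ is convex. So a generic segment between two such chambers passes through a gallery of such chambers, and this gallery lifts to a path in $\cD_{K-1}$.

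A positive word that is not reduced can be rewritten as $p\,s\,s\,\tilde w$, with $p$ positive and $\ell(sw)>\ell(w)$. Suppose $xpss\tilde w\in\cD_{K-1}$, and put $x'=xps$. For $c\in C$, \eqref{eq:fold} and \eqref{eq:apt} give $\phi_{x'}(wc)\le\phi_{x'}(swc)=0$. So $x'\tilde w\in\cD_{K-1}$. By the previous paragraph applied to $x'$, it is joined to $x's\tilde w$ in $\cD_{K-1}$. The word $ps\tilde w$ is shorter than the one we started with, and induction finishes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{faithful}}\label{sec:pf}
\begin{proof}
Suppose $F_g$ is a multiple of $F$. A path from $1$ to $g$ lies in $\cD_K$ for large $K$, and its endpoints lie in $\cD_0$. By Lemma \ref{descend} there is such a path in $\cD_0$. Now take $K=0$. Since $\Pi_g=\Pi_1$, Lemma \ref{lower} lets us assume that $\mu\le\mu(1)$ along the path.

The factors of $F$ are additive characters of $U$. So $\Pi_1$ is the box with opposite corners $0$ and $\kappa=d_j\sum_s\alpha_s$. Every $s$ has an infinite label, so $(\kappa,\alpha_s)<0$ for all $s$. Thus $\kappa\in Z$ and $\gamma_1=\kappa$, and Lemma \ref{edge} gives $\mu(s)>\mu(1)$. Also $s^{-1}\notin\cD_0$, because $F$ is not right $U_s$-invariant. The path therefore cannot leave $1$, and $g=1$.
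\end{proof}

\section{Finite quotients of the pure Artin group}\label{sec:pure}

Let $\Sigma$ be the Davis complex of $W$ with its CAT(0) metric \cite{Da}. For a root $\beta\in V$, let $\Sigma^\beta$ be the \emph{wall} fixed by the reflection in $\beta$. Since $\Sigma$ is built from Coxeter polytopes and $W$ acts cocompactly, there is $\varepsilon\in(0,1)$ with the following properties.
\begin{itemize}
\item Walls that meet a common ball of radius $2\varepsilon$ have a common point.
\item Let $X$ be a nonempty intersection of walls, and let $V_X$ be the span of their roots. Then the $\varepsilon$-neighborhood of $X$ is canonically isometric to $X\times B_X$, where $B_X$ is the $\varepsilon$-ball in the Euclidean space $V_X$.
\end{itemize}
In particular, a geodesic with two points on a wall lies in that wall.

For a set $\cB$ of roots, put
\[
M_\cB=(V^*\times\Sigma)\setminus\bigcup_{\beta\in\cB}(\ker\beta\times\Sigma^\beta).
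\]
Let $M$ be the space obtained when $\cB$ is the set of all roots. The group $W$ acts freely on $M$. Cover $M$ by the products of the open star of the barycenter of a cell with an open chamber in $V^*$ of the stabilizer of that cell. As in \cite[Section 3]{Pa}, the nerve of this cover is the Salvetti complex. Hence $\pi_1(M/W)=A$ and $\pi_1(M)=PA$. The meridians around $\ker\beta\times\Sigma^\beta$ are the elements $xs^2x^{-1}$ with $\bar x\alpha_s=\pm\beta$.

Locally, the set removed from $V^*\times\Sigma$ is the product of a contractible space with a finite complex hyperplane arrangement. So $\pi_1(M_\cB)$ is the quotient of $PA$ by the meridians of the walls not represented in $\cB$. If $\cB$ is finite, then $M_\cB$ is covered by finitely many products of convex open sets, so $\pi_1(M_\cB)$ is finitely generated.

\begin{theorem}\label{pure}
For every nontrivial $g\in PA$ there are a finite set $\cB_0$ of positive roots and a homomorphism from $\pi_1(M_{\cB_0})$ to a finite group $Q$ that does not kill $g$.
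\end{theorem}
\begin{proof}
By Theorem \ref{faithful}, $F$ and $gF$ are linearly independent. They remain so on the invariant set of sequences of period $2N$, if $N$ is large. Let $\cR_N$ be the polynomial ring of that set.

Give a variable of grade $\nu$ in layer $k$ the \emph{weight} $(-1)^k\nu$. By \eqref{eq:action}, an element $x\in A$ transforms weights by $\bar x$. It also preserves the ideal $\mathfrak m$ generated by the variables, since the trivial sequence is fixed.

Let $\Omega\subset\Lambda$ be the finite set of weights of all divisors of the monomials of $F$ and $gF$. Choose $n$ so that none of these monomials lies in $\mathfrak m^n$. Let $\mathfrak a$ be the ideal generated by $\mathfrak m^n$ and all weight vectors whose weight is not in $\Omega$. Then $\mathfrak a$ is a $PA$-invariant monomial ideal of finite codimension, and $F$ and $gF$ are independent modulo $\mathfrak a$. Let $E$ be the weight space of $\cR_N/\mathfrak a$ that contains $F$. We obtain a homomorphism $PA\to PGL(E)$ that does not kill $g$.

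Let $\cB_0$ be the set of positive roots that have a nonzero multiple in $\deg\Omega$. Consider a meridian $xs^2x^{-1}$ with $\pm\bar x\alpha_s\notin\cB_0$. The ideal $x^{-1}\mathfrak a$ contains the $U_s$-coordinates of every layer. On sequences in $U^s$, the element $s^2$ acts as $\sigma_s^{-2}$, which multiplies each weight space by a sign. So the meridian acts on $E$ by a scalar.

The homomorphism therefore factors through $\pi_1(M_{\cB_0})$. Its image is a finitely generated linear group, which is residually finite by Malcev's theorem.
\end{proof}

\section{Closing up the walls}\label{sec:close}

Fix $g$, $\cB_0$ and $Q$ as in Theorem \ref{pure}, and represent $g$ by a loop in $M$. Let $W_0$ be as in Theorem \ref{HW}.

\subsection{Markings}

\begin{definition}\label{marking}
A \emph{marking} consists of the following data.
\begin{itemize}
\item A quasiconvex subgroup $H\le W_0$.
\item A set $\cB$ of roots that is a finite union of $H$-orbits and contains no opposite pair. The corresponding walls are called \emph{marked}.
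\item An $H$-invariant \emph{labeling} $\lambda:\cB\to\cB_0$ with this property: for each $y\in\Sigma$ there is $w\in W$ such that $w\beta=\lambda(\beta)$ for all $\beta\in\cB$ with $y\in\Sigma^\beta$.
\item A principal $Q$-bundle $\cE$ over $M_\cB/H$ with nontrivial monodromy along $g$.
\end{itemize}
A \emph{stratum} is a nonempty intersection $X$ of marked walls, including $\Sigma$ as the empty intersection. Its \emph{rank} is $\dim V_X$. It is \emph{closed} if its stabilizer $H_X$ in $H$ acts cocompactly on it.
\end{definition}

Theorem \ref{pure} gives a marking with $H=1$, $\cB=\cB_0$ and $\lambda$ the identity. Our aim is a marking in which $\Sigma$ is closed.

Let $o\in\Sigma$. Every marked wall comes within a bounded distance of the quasiconvex set $Ho$. If several marked walls contain a point $y$, then each contains a geodesic from $y$ to a point near $Ho$. By hyperbolicity, they all pass boundedly close to a point of $Ho$ nearest to $y$. Hence there are finitely many $H$-orbits of strata.

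For the rest of the section, fix a marking and a stratum $X$ of maximal rank among those that are not closed. Take $o\in X$, and let $\cB_X$ be the set of roots in $\cB$ whose walls contain $X$. Let $G\le W_0$ be the subgroup that fixes $V_X$ pointwise. It has finite index in the centralizer of the reflections in $\cB_X$, so it acts cocompactly on $X$. The roots of $\cB_X$ have distinct labels, so $H_X$ fixes each of them. Thus $H_X=H\cap G$, and this subgroup is quasiconvex.

Let $p:\Sigma\to X$ be the nearest point projection, and put
\[
\tau(y)=d(p(y),H_Xo),\qquad O=\{y\in\Sigma:\tau(y)>D\},
\]
where $D$ is a large constant.

\subsection{The far part of a stratum}

We will use the standard fact that, for subgroups $H_1,H_2\le W$, the intersection of bounded neighborhoods of $H_1o$ and $H_2o$ lies in a bounded neighborhood of $(H_1\cap H_2)o$. In particular, a point that is near both $X$ and $Ho$ is near $H_Xo$.

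\begin{lemma}\label{far}
There is a constant $c$ such that the following hold for all large $D$.
\begin{enumerate}
\item For $y\in O$ we have $d(y,Ho)\ge d(y,X)+\tau(y)-c$.
\item Every marked wall that meets $O$ contains $X$.
\item If $h\in H\setminus H_X$, then $hO\cap O=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof ``near'' means within a distance that does not depend on $y$ or $D$. Let $\tau(y)$ be large. Let $k\in H_Xo$ be nearest to $p(y)$, and let $k'\in Ho$ be nearest to $y$. The geodesic $[y,k]$ passes near $p(y)$ and then stays near $[p(y),k]\subset X$. It also passes near $k'$ and then stays near $Ho$. The common part of these two terminal segments is near $H_Xo$, so it has bounded length by the choice of $k$. Hence $k'$ is near $k$. This proves (1). It also shows that any geodesic from $y$ to a point near $Ho$ passes near $p(y)$ and then stays near $X$ until it is near $k$.

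\emph{Claim.} For each $c_1$ there is $c_2$ such that a marked wall not containing $X$ does not come within $c_1$ of any $z\in X$ with $\tau(z)>c_2$.

Indeed, a marked wall that comes within $c_1$ of a point of $X$ with $\tau$ large passes near $H_Xo$, by the first paragraph. There are finitely many $H_X$-orbits of such walls, so we may consider a single one, $\Sigma^\beta$, with reflection $r$. The points of $X$ within $c_1$ of $\Sigma^\beta$ lie in a bounded neighborhood of $G_ro$, where $G_r$ is the centralizer of $r$ in $G$. If $G_r$ is trivial we are done.

Otherwise an element of infinite order commutes with $r$ and with the reflections in $\cB_X$. Its centralizer in $W$ is finite-by-cyclic, so these reflections generate a finite group. Thus $X\cap\Sigma^\beta$ is a stratum. It has larger rank than $X$, so it is closed, and it lies in a bounded neighborhood of $Ho$. It is also $G_r$-invariant. So $G_ro$ lies in a bounded neighborhood of $H_Xo$, which proves the claim.

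A marked wall through $y\in O$ contains a geodesic from $y$ to a point near $Ho$, so it passes near $p(y)$. The claim gives (2).

Suppose $y\in O\cap hO$. A shortest geodesic from $y$ to $Ho$ has a terminal segment of length about $D$ that stays near both $X$ and $hX$. By the claim, every marked wall containing $hX$ contains $X$. As the ranks agree, $hX=X$, which proves (3).
\end{proof}

Fix $D$ large enough for Lemma \ref{far}, and larger than $c$ and the hyperbolicity constants used below. By part (1), we may also assume that $HO$ misses a ball about $o$ that contains the projection of the loop $g$.

By Theorem \ref{HW} there is a finite index subgroup $G'\le G$ that contains $H_X$, retracts onto $H_X$, and satisfies
\begin{equation}\label{eq:deep}
d(fH_Xo,H_Xo)>6D\qquad\text{for all }f\in G'\setminus H_X .
\end{equation}

\subsection{Erasing walls}

By Lemma \ref{far}(2), the spaces $M_\cB$ and $M_{\cB_X}$ have the same part over $O$. Call this part $M_O$.

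\begin{lemma}\label{erase}
There is a principal $Q$-bundle $\cE'$ over $M_{\cB_X}/G'$ such that $\cE$ and $\cE'$ have isomorphic pullbacks to $M_O/H_X$.
\end{lemma}
\begin{proof}
Let $V_0$ be the span of $\lambda(\cB_X)$. Choose $v_0\in V^*$ that vanishes on $V_0$ and has absolute value greater than $2$ on every root in $\cB_0\setminus V_0$.

The marked walls that meet the $2\varepsilon$-ball about a point of $X$ have a common point. So there is $w\in W$ that sends all of their roots to their labels, and $\langle w^{-1}v_0,\beta\rangle=\langle v_0,\lambda(\beta)\rangle$ for these roots. These conditions are affine and $H_X$-invariant. A partition of unity therefore gives a continuous $H_X$-equivariant map $\mathbf v:X\to V^*$ with
\[
\langle\mathbf v(z),\beta\rangle=\langle v_0,\lambda(\beta)\rangle\qquad\text{for all }\beta\in\cB\text{ with }d(z,\Sigma^\beta)<\varepsilon .
\]
This number is $0$ if $\beta\in\cB_X$. Otherwise $\beta\notin V_X$, so $\lambda(\beta)\notin V_0$ and the number has absolute value greater than $2$.

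Let $L$ be the connected space of pairs $(a,b)\in B_X\times B_X$ such that no root of $\cB_X$ is orthogonal to both $a$ and $b$. Identify the $\varepsilon$-neighborhood of $X$ with $X\times B_X$, and define
\[
\iota:X\times L\to M_\cB,\qquad \iota(z,a,b)=\big((a,\cdot)+\mathbf v(z),\ (z,b)\big).
\]
The image avoids the sets removed for $\beta\in\cB_X$, by the definition of $L$. Any other marked wall $\Sigma^\beta$ through $(z,b)$ meets $X$, so the form is positive definite on $V_X+\R\beta$. Then $|(a,\beta)|<2$, and $(a,\cdot)+\mathbf v(z)$ does not vanish on $\beta$. Thus $\iota$ is well defined, and it is $H_X$-equivariant.

In the other direction, define $q:M_{\cB_X}\to X\times L$ by $q(v,y)=(p(y),a,b)$. Here $a$ is the vector of $V_X$ that represents $v|_{V_X}$, shrunk radially into $B_X$. The point $(p(y),b)$ lies on $[p(y),y]$, at distance $\varepsilon d/(1+d)$ from $X$, where $d=d(y,X)$. The map $q$ is $G$-equivariant, with $G$ acting trivially on $L$.

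On $M_O$, the map $\iota q$ is $H_X$-equivariantly homotopic to the identity. To see this, move $v$ along a straight line and $y$ along a geodesic. This does not change $p(y)$. For $\beta\in\cB_X$, it does not change whether $\langle v,\beta\rangle=0$ or whether $y\in\Sigma^\beta$.

The bundle $\iota^*\cE$ is given by a homomorphism $H_X\times\pi_1(L)\to Q$. Composing with the retraction $G'\to H_X$ gives a bundle over $(X/G')\times L$ whose pullback to $(X/H_X)\times L$ is $\iota^*\cE$. Let $\cE'$ be its pullback under $q$.
\end{proof}

\subsection{Cutting and pasting}

\begin{lemma}\label{surgery}
There is a marking in which all strata of rank greater than that of $X$ are closed, and which has fewer orbits of non-closed strata of the same rank as $X$.
\end{lemma}
\begin{proof}
By Lemma \ref{far}(3), $\{\tau>D\}/H_X$ embeds in $\Sigma/H$. By \eqref{eq:deep}, $\{\tau<3D\}/H_X$ embeds in $\Sigma/G'$. Let $Y_1$ be $\Sigma/H$ with the image of $\{\tau\ge3D\}$ removed. Let $Y_2$ be $\Sigma/G'$ with the image of $\{\tau\le D\}$ removed. Glue $Y_1$ to $Y_2$ along the \emph{collar} $\{D<\tau<3D\}/H_X$, which is open in both.

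Since $\tau$ is $1$-Lipschitz, every unit ball in the result is a unit ball of $\Sigma/H$ or of $\Sigma/G'$. So the result is a covering space of $\Sigma/W_0$. Its component containing the image of $o$ is $Y=\Sigma/H'$ for a subgroup $H'\le W_0$.

Use the marked roots, labels and bundle $(\cB,\lambda,\cE)$ over $Y_1$, and use $(\cB_X,\lambda,\cE')$ over $Y_2$. The latter data make sense because $G'$ fixes the roots in $\cB_X$. The two sets of data agree over the collar by Lemmas \ref{far}(2) and \ref{erase}. They therefore define an $H'$-invariant labeled set of roots $\cB'$ and a bundle over $M_{\cB'}/H'$. The condition on labels in Definition \ref{marking} is local, so it still holds. The monodromy along $g$ is unchanged, by the choice of $D$. It remains to check quasiconvexity and to count orbits.

\emph{The subgroup $H'$ is quasiconvex.} Define a function $\rho$ on $Y$ to be $d(\cdot,Ho)$ on $Y_1$ and $d(\cdot,X)$ on $Y_2\setminus Y_1$. Its sublevel sets are bounded. On the collar the two distances differ by at most $3D$, by Lemma \ref{far}(1). It suffices to bound $\rho$ uniformly on geodesic loops based at the image of $o$.

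Fix $R$ much larger than $D$. Suppose that the supremum of $\rho$ on such a loop is much larger than $R$. Let $y$ be a point of the loop where $\rho$ is within $1$ of this supremum, and consider the subsegment of length $2R$ centered at $y$. In a hyperbolic space, a geodesic segment far from $X$ has a projection to $X$ of bounded diameter. So if the subsegment meets $\{\tau=2D\}$, it stays in the collar. In every case it lies entirely in $Y_1$ or entirely in $Y_2$.

Now lift the subsegment to $\Sigma$. It is far from the quasiconvex set $Ho$, or from $X$, respectively. So the distance to this set at one of its endpoints exceeds the distance at its midpoint by $R$, up to a bounded error. Since $R$ is much larger than $D$, this contradicts the choice of $y$.

\emph{Counting orbits.} The image of $X$ in $Y$ is $X/G'$, which is compact. A marked wall of $Y$ that meets $Y_2$ also meets $X/G'$, as we see by following the geodesic to $X$. The other marked walls come from the old marking. So $\cB'$ has finitely many orbits.

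Finally, consider a stratum of $Y$ whose rank is at least that of $X$. If it meets $Y_2$, then it is the image of $X$, and it is closed. If not, it is an unchanged stratum of the old marking, outside the orbit of $X$.
\end{proof}

\section{Residual finiteness}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g\in A$ be nontrivial. If $g\notin PA$, then $g$ survives in a finite quotient of the linear group $W$. Otherwise, Theorem \ref{pure} gives a marking for $g$. Ranks of strata are at most $|S|$, and each marking has finitely many orbits of strata. So finitely many applications of Lemma \ref{surgery} produce a marking in which $\Sigma$ is closed.

The subgroup $H$ of this marking has finite index in $W$. Hence $\pi_1(M/H)$ has finite index in $A$. Restricting $\cE$ to $M/H$ gives a homomorphism $\pi_1(M/H)\to Q$ that does not kill $g$. Its kernel is a finite index subgroup of $A$ that does not contain $g$.
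\end{proof}

\begin{proof}[Proof of Corollary \ref{triangle}]
A Coxeter group on three generators is word hyperbolic unless its labels are $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. The Artin groups with these three sets of labels are residually finite by \cite{Sq}; see also \cite{J1,J2}. Theorem \ref{main} covers all the others.
\end{proof}

\end{document}
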